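\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.25in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Tor}{\mathcal{T}\!\mathit{or}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
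\newcommand{\cT}{\mathcal{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\title{On Koll\'ar vanishing for fibrations in rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\colon X\to S$ be a proper surjective morphism of regular excellent schemes, of any dimension and any characteristic. We prove that $R^if_*\cO_X=0$ for all $i>0$ if the generic fiber is a smooth geometrically rational surface. In particular, the special fiber of a regular model of such a surface has the same $\cO$--cohomology as a point. In arbitrary relative dimension, we prove that these sheaves are killed by the torsion order of the generic fiber.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the cohomology of the structure sheaf along a fibration in positive or mixed characteristic. Our varieties need not be defined over a field (see Section~\ref{ss:notation}).

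\begin{defn}
A proper surjective morphism of varieties $f\colon X\to S$ satisfies \emph{Koll\'ar vanishing} if the natural map $\cO_S\to Rf_*\cO_X$ is an isomorphism.
\end{defn}

Koll\'ar proved that a surjective morphism of smooth complex projective varieties has this property as soon as its general fiber $V$ is connected and $H^i(V,\cO_V)=0$ for $i>0$ \cite[Theorem 7.1]{Kol86}. This covers all rationally connected fibrations, however bad their degenerate fibers are.

In residue characteristic $p>0$, the sheaves $R^if_*\cO_X$ may have torsion, and the theorem breaks down. It fails already for smooth families of Enriques surfaces (see Example~\ref{ex:enriques}).

Several positive results are nevertheless available. Chatzistamatiou and R\"ulling proved Koll\'ar vanishing for projective birational morphisms of regular excellent schemes \cite{CR11,CR15}. Related invariance results over Dedekind schemes and over non--archimedean fields can be found in \cite{Ama26,MRS26}. In positive relative dimension, there are vanishing theorems for Witt vector cohomology tensored with $\Q$ \cite{CR12,BER12}, which does not see the torsion in question. Finally, Bernasconi and Koll\'ar treated three--dimensional Mori fiber spaces with perfect residue fields of characteristic $p>5$, by means of the minimal model program \cite{BK23}. This leaves the following question: does a morphism of regular varieties satisfy Koll\'ar vanishing if its generic fiber is smooth and \emph{separably rationally connected}?

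In dimension at most two, these fibers are exactly the geometrically rational ones. We answer the question in this case, with no restriction on the characteristic, the residue fields or the dimension of the base.

\begin{thm}\label{intro:surfaces}
Let $f\colon X\to S$ be a proper surjective morphism of varieties. Assume that $S$ is regular, and that $X$ is regular or, more generally, Cohen--Macaulay of klt type. If the generic fiber of $f$ is birational to a smooth projective geometrically rational variety of dimension $r\leq 2$, then $f$ satisfies Koll\'ar vanishing.
\end{thm}

\begin{rem}
\begin{enumerate}
\item By Grothendieck duality, it follows that $R^rf_*\omega_X\cong\omega_S$ and that $R^jf_*\omega_X=0$ for $j\neq r$.
\item The morphism $f$ need not be flat, and its generic fiber need not have a rational point.
\item The smooth model of the generic fiber cannot be replaced by a regular one, as quasi--elliptic fibrations show. In mixed characteristic, a smooth model always exists.
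\end{enumerate}
\end{rem}

Over a discrete valuation ring, the theorem describes all regular degenerations.

\begin{cor}\label{intro:dvr}
Let $R$ be an excellent discrete valuation ring with residue field $k$. Let $X$ be a regular, flat and proper $R$--scheme whose generic fiber is a smooth projective geometrically rational surface. Then $H^0(X_k,\cO_{X_k})=k$ and $H^i(X_k,\cO_{X_k})=0$ for $i>0$. If $R$ is complete, then $\Pic(X)\to\Pic(X_k)$ is an isomorphism.
\end{cor}

In higher relative dimension, we bound the failure of Koll\'ar vanishing by the \emph{torsion order} of the generic fiber \cite{CL17,Kah17}. This is the least positive multiple of the diagonal that decomposes in the sense of Bloch and Srinivas \cite{BS83} (see Definition~\ref{def:torsion order}). It is finite for rationally chain connected varieties.

\begin{thm}\label{intro:torsion}
Let $f\colon X\to S$ be a proper surjective morphism of varieties, with $X$ and $S$ as in Theorem~\ref{intro:surfaces}. Assume that the generic fiber is birational to a smooth projective geometrically integral variety $V$ of torsion order $N<\infty$. Then
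\[ N\cdot R^if_*\cO_X=0\quad\text{for all } i>0. \]
In particular, $f$ satisfies Koll\'ar vanishing if $N$ is invertible on $S$, for instance if $V$ is stably rational or retract rational.
\end{thm}

\begin{rem}
\begin{itemize}
\item The factor $N$ cannot be omitted (see Example~\ref{ex:enriques}).
\item A geometrically rational surface can have torsion order greater than one, so Theorem~\ref{intro:torsion} does not contain Theorem~\ref{intro:surfaces}.
\item Both theorems can be applied in towers (see Theorem~\ref{thm:towers}). In mixed characteristic, this covers the rationally connected threefolds that are birational to a conic bundle or a del Pezzo fibration. We do not answer the question for all separably rationally connected fibers of dimension three or more.
\end{itemize}
\end{rem}

The proofs take place in the colimit $\cH^i(F)$ of the groups $H^i(B,\cO_B)$, where $B$ runs through the projective models over $S$ of a function field $F$. A class in $H^i(X,\cO_X)$ can be evaluated at $F$--points of $X$, with values in $\cH^i(F)$. We show that this evaluation is constant along rational curves, and extend it to coherent sheaves by taking traces. This lets zero--cycles act as in \cite{BS83,CR11}, with no need for resolution of singularities. It also shows that no class dies in the function field of a smooth projective variety with $\chi(\cO)=1$. By a theorem of Colliot-Th\'el\`ene \cite{CT83}, two rational points of a geometrically rational surface become rationally equivalent over such a field.

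\section{Preliminaries}

\subsection{Notation and terminology}\label{ss:notation}
By a \emph{variety}, we mean a separated integral Noetherian scheme which is excellent and has a dualizing complex. A variety over a field is also assumed to be of finite type over it. A normal variety $X$ is \emph{of klt type} if there is a $\Q$--divisor $\Delta\geq 0$ such that $K_X+\Delta$ is $\Q$--Cartier and all discrepancies of $(X,\Delta)$, on all normal proper birational models, are greater than $-1$.

A subscript denotes base change. For sheaves, this always means the ordinary pullback. We write $G_0(Y)$ for the Grothendieck group of coherent sheaves on $Y$.

\subsection{Traces}
A perfect complex $P$ on a Noetherian scheme $B$ has trace maps
\[ \tr\colon \Hom_{D(B)}(P,P\otimes\cO_B[i])\to H^i(B,\cO_B). \]
We use the following properties (see \cite[V.3.7]{Ill71}).
\begin{enumerate}[label=\textup{(T\arabic*)}]
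\item\label{T1} Traces commute with derived pullback.
\item\label{T2} For $\xi\in H^i(B,\cO_B)$, the trace of $\mathrm{id}_P\otimes\xi$ is $\rk(P)\,\xi$.
\item\label{T3} Suppose that $P$ has a finite filtration by subcomplexes with perfect graded pieces. If a map of complexes $u\colon P\to P\otimes\cO_B[i]$ respects the filtration, then $\tr(u)$ is the sum of the traces on the graded pieces.
\end{enumerate}

\subsection{Zero--cycles}
Let $F$ be a field. For a projective $F$--scheme $Y$, sending a closed point to its structure sheaf defines a homomorphism $\CH_0(Y)\to G_0(Y)$, which commutes with extensions of $F$. We use it without further mention.

\begin{defn}\label{def:torsion order}
Let $V$ be a smooth projective geometrically integral variety over $F$, and let $\delta\in V(F(V))$ be its generic point. The \emph{torsion order} of $V$ is the least $N\geq 1$ such that $N\delta$ lies in the image of $\CH_0(V)\to\CH_0(V_{F(V)})$. It is infinite if there is no such $N$.
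\end{defn}

Retract rational varieties, and hence stably rational ones, have torsion order one \cite[Lemme 1.5]{CTP16}.

\begin{lem}\label{lem:modification}
Let $\nu\colon V'\to V$ be a birational morphism of projective varieties over $F$.
\begin{enumerate}
\item\label{itm:lift} If $V$ is regular, then $\nu_*\colon G_0(V')\to G_0(V)$ is surjective.
\item\label{itm:gysin} If $V$ is smooth and geometrically integral, then there is a homomorphism $\nu^!\colon\CH_0(V)\to\CH_0(V')$, compatible with extensions of $F$, such that $\nu^!(x)=\nu^{-1}(x)$ whenever $\nu$ is an isomorphism over a neighborhood of the closed point $x$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $V$ is regular, and let $v\in V$ be any point. A regular system of parameters at $v$ defines a valuation of $F(V)$ with center $v$ and residue field $k(v)$. Its center $v'\in V'$ then has residue field $k(v)$ as well. Hence $\nu_*[\cO_{\overline{\{v'\}}}]$ equals $[\cO_{\overline{\{v\}}}]$ up to classes supported in smaller dimension, and \ref{itm:lift} follows by induction.

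If $V$ is smooth, then the graph $V'\to V'\times_F V$ is a regular embedding. For \ref{itm:gysin}, we take $\nu^!(z)$ to be the Gysin pullback of $[V']\times z$ along it (see \cite[Section 8.1 and Example 6.2.9]{Ful98}).
\end{proof}

Now let $V$ be a smooth projective geometrically rational surface over $F$. It is already rational over a separable closure $F^s$ \cite{Coo88}. Let $T$ be the torus with character group $\Pic(V_{F^s})$, and let $A_0(V)\subseteq\CH_0(V)$ be the subgroup of classes of degree zero. Bloch's method \cite{Blo81} gives an exact sequence
\[ H^1\bigl(F,K_2(F^s(V))/K_2(F^s)\bigr)\to A_0(V)\xrightarrow{\ \Phi\ }H^1(F,T), \]
where $\Phi$ commutes with extensions of $F$. Colliot-Th\'el\`ene proved that the group on the left vanishes in the presence of a rational point.

\begin{thm}[\cite{CT83}]\label{thm:CT}
If $V(F)\neq\emptyset$, then $\Phi\colon A_0(V)\to H^1(F,T)$ is injective.
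\end{thm}

\begin{cor}\label{cor:splitting variety}
Let $V$ be a smooth projective geometrically rational variety of dimension at most two over $F$, and let $x,y\in V(F)$. There is a smooth projective geometrically integral variety $Y$ over $F$ such that $\chi(Y,\cO_Y)=1$ and $x=y$ in $\CH_0(V_{F(Y)})$.
\end{cor}
\begin{proof}
If $\dim V\leq 1$, then $V$ is a point or $\bP^1_F$, and we take $Y=\Spec F$. Otherwise, let $U$ be a $T$--torsor with class $\Phi(x-y)$. Every torus over a field has a smooth projective equivariant compactification \cite{CTHS05}. Twisting such a compactification of $T$ by $U$ gives a smooth projective compactification $Y$ of $U$. It is toric over $F^s$, so $\chi(Y,\cO_Y)=1$. Since $U$ has an $F(Y)$--point, $\Phi(x-y)$ vanishes over $F(Y)$, and Theorem~\ref{thm:CT} applies over that field.
\end{proof}

\section{Proofs of the main theorems}

Our statements are local on the base. Until Theorem~\ref{thm:towers}, we therefore fix an affine variety $S=\Spec A$ with function field $K$. All fields are finitely generated extensions of $K$, and all morphisms are over $S$.

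\subsection{Cohomology of function fields}

A \emph{model} of a field $F$ is an integral projective $S$--scheme with function field $F$. Any two models are dominated by a third one, which can be taken to be normal since $A$ is excellent. A property holds for \emph{high} models if it holds for all models dominating a given one.

\begin{defn}
We set
\[ \cH^i(F)\coloneqq\varinjlim_B H^i(B,\cO_B), \]
where $B$ runs through the models of $F$.
\end{defn}

Let $Z$ be a projective $S$--scheme and let $\xi\in H^i(Z,\cO_Z)$. A point $z\in Z(F)$ extends to a morphism $B\to Z$ for every high model $B$ of $F$. Pulling back $\xi$ defines its \emph{value} $\xi(z)\in\cH^i(F)$. In particular, a field extension $F\subseteq F'$ induces a map $\cH^i(F)\to\cH^i(F')$, and values are compatible with these maps.

\begin{lem}\label{lem:inject}
Let $X\to S$ be a proper surjective morphism of varieties. If $X$ is regular, or Cohen--Macaulay of klt type, then $H^i(X,\cO_X)$ injects into $\cH^i(K(X))$.
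\end{lem}
\begin{proof}
By Chow's lemma, high models dominate $X$. It is thus enough to recall why $\pi^*$ is injective on $H^i(X,\cO_X)$ for a proper birational morphism $\pi\colon B\to X$ with $B$ normal.

If $X$ is regular, then $R\pi_*\cO_B$ is perfect of rank one. A class $\xi$ with $\pi^*\xi=0$ acts as zero on this complex, so $\xi=0$ by \ref{T2}.

Suppose that $(X,\Delta)$ is klt, and write $K_B+\Delta_B=\pi^*(K_X+\Delta)$. If a rational function $s$ satisfies $K_X+\operatorname{div}(s)\geq 0$ on an open set, then $K_B+\Delta_B+\operatorname{div}(s)\geq 0$ on its preimage. The coefficients of $\Delta_B$ are less than one, so $K_B+\operatorname{div}(s)\geq 0$ there. Hence $\pi_*\omega_B=\omega_X$. If $X$ is Cohen--Macaulay, the inclusion of the lowest cohomology sheaf of $R\pi_*\omega_B^\bullet$ is then a section of $R\pi_*\omega_B^\bullet\to\omega_X^\bullet$. By duality, $\cO_X\to R\pi_*\cO_B$ splits.
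\end{proof}

Everything else rests on the next statement. Its point is that along a family of curves, the only obstruction sits in the top direct image, and can be tested in codimension one on the base.

\begin{prop}\label{prop:curves}
Let $Z$ be a projective $S$--scheme and let $\xi\in H^i(Z,\cO_Z)$. For every morphism $\gamma\colon\bP^1_F\to Z$, we have $\xi(\gamma(0))=\xi(\gamma(\infty))$ in $\cH^i(F)$.
\end{prop}
\begin{proof}
For a model $B$ of $F$, let $W\subseteq\bP^1_B\times_S Z$ be the closure of the graph of $\gamma$, with projection $\rho\colon W\to B$. The graph is an $F$--point of a Hilbert scheme which is projective over $S$, so $\rho$ is flat for high $B$. We choose $B$ normal and such that, in addition, $0$ and $\infty$ extend to sections $s_0,s_\infty\colon B\to W$. It suffices to show that the two maps
\[ s_0^*,s_\infty^*\colon R\rho_*\cO_W\to\cO_B \]
are equal in $D(B)$.

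Since $B$ is normal and the generic fiber is $\bP^1_F$, we have $\rho_*\cO_W=\cO_B$, and $M\coloneqq R^1\rho_*\cO_W$ is a torsion sheaf. There are no further direct images, as the fibers of $\rho$ are curves. Both maps are the identity on $\cO_B$, so their difference comes from an element
\[ e\in\Hom(M[-1],\cO_B)=\Ext^1(M,\cO_B)\cong\Hom(M,F/\cO_B). \]
Here $F$ is viewed as a constant sheaf, and the last isomorphism holds because $M$ is torsion. Note that $s_\infty^*$ splits $R\rho_*\cO_W$ as $\cO_B\oplus M[-1]$, so $e$ vanishes exactly when $s_0^*=s_\infty^*$, and the same holds after localization. By normality, a section of $F/\cO_B$ is zero if it is zero at all points of codimension one. We may therefore localize at such a point, with local ring $R$.

The morphism $W_R\to\bP^1_R$ is projective and birational, and $\bP^1_R$ is a regular surface. Hence there is a composition of blow--ups of closed points $W'\to\bP^1_R$ which factors through $W_R$ \cite[Tag 0AHI]{Stacks}. We have $R\Gamma(W',\cO_{W'})=R$, and both sections lift to $W'$ by the valuative criterion. Thus $s_0^*$ and $s_\infty^*$ both agree with the map $R\Gamma(W_R,\cO_{W_R})\to R\Gamma(W',\cO_{W'})=R$.
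\end{proof}

\subsection{The trace pairing}

Fix a projective $S$--scheme $Z\subseteq\bP^n_S$ and a class $\xi\in H^i(Z,\cO_Z)$. Let $B$ be a model of $F$, let $g\colon Z_B\to B$ be the projection, and let $\cG$ be a coherent sheaf on $Z_B$. The \emph{torsion} of $\cG$ is the subsheaf of sections that vanish on $Z_F$. We call $\cG$ \emph{admissible} if it has Tor--dimension at most one over $B$.

If $\cG$ is admissible, then $Rg_*\cG$ is perfect and $\xi$ acts on it. We denote the trace of this action by
\[ \tr(\xi\mid\cG)\in H^i(B,\cO_B). \]
Concretely, a finite affine cover of $Z$ gives a \v{C}ech complex $C(\cG)$ of $\cO_B$--modules representing $Rg_*\cG$, on which $\xi$ acts by cup product with a cocycle. The functor $C$ is exact. By \ref{T3}, the trace is therefore additive in short exact sequences of admissible sheaves.

\begin{lem}\label{lem:flatten}
Let $\cG$ be a coherent sheaf on $Z_B$.
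\begin{enumerate}
\item\label{itm:flatten} For every high model $B'$ of $F$, the sheaf $\cG_{B'}$ is admissible, and its quotient by its torsion is flat over $B'$.
\item\label{itm:basechange} Assume that $\cG$ is admissible. Let $u\colon B'\to B$ be a morphism from a model of some field, and let $b\in B$ be the image of the generic point. If $\cG$ is flat over $B$ at all points above $b$, then $\cG_{B'}$ is admissible and $\tr(\xi\mid\cG_{B'})=u^*\tr(\xi\mid\cG)$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose an exact sequence $0\to\cK\to\cE\to\cG\to 0$ on $\bP^n_B$ with $\cE$ locally free.

The identity of $\cG_F$ is an $F$--point of a Quot scheme of $\cG$, which is projective over $B$. For high $B'$, it extends to a flat quotient of $\cG_{B'}$, and this is necessarily the quotient by the torsion. The same applies to $\cK$. Since the image of $\cK_{B'}\to\cE_{B'}$ is the quotient of $\cK_{B'}$ by its torsion, $\cG_{B'}$ is admissible for high $B'$. This proves \ref{itm:flatten}.

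In \ref{itm:basechange}, the sheaf $\cK$ is flat over $B$. The kernel of $\cK_{B'}\to\cE_{B'}$ is $\Tor_1^{\cO_B}(\cG,\cO_{B'})$, which vanishes over the generic point of $B'$ by assumption. As $\cK_{B'}$ is flat over $B'$, this kernel is zero. Hence $\cG_{B'}$ is admissible and $Lu^*C(\cG)=C(\cG_{B'})$, so we conclude by \ref{T1}.
\end{proof}

The flatness assumption in \ref{itm:basechange} is automatic when $u$ is dominant. For every coherent sheaf $\cG$ on $Z_B$, we may thus define
\[ t(\cG)\in\cH^i(F) \]
as the class of $\tr(\xi\mid\cG_{B'})$ for any high model $B'$ of $F$.

\begin{lem}\label{lem:torsion}
If $\cG_F=0$, then $t(\cG)=0$.
\end{lem}
\begin{proof}
Let $\cN$ be the pushforward of $\cG$ along the zero section $Z_B\to Z\times_S\bP^1_B$. Its ordinary restrictions to the sections $0$ and $\infty$ are $\cG$ and $0$. By Lemma~\ref{lem:flatten}\ref{itm:flatten}, there is a model $W$ of $F(\bP^1)$ dominating $\bP^1_B$ such that $\cN_W$ is admissible. Set
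\[ \theta\coloneqq\tr(\xi\mid\cN_W)\in H^i(W,\cO_W). \]
The generic fiber of $W\to B$ is $\bP^1_F$, which gives a morphism $\gamma\colon\bP^1_F\to W$. For a high model $B'$ of $F$, the points $\gamma(0)$ and $\gamma(\infty)$ extend to morphisms $u_0,u_\infty\colon B'\to W$. They lie over the sections $0$ and $\infty$ of $\bP^1_B$, so the pullbacks of $\cN_W$ along them are $\cG_{B'}$ and $0$.

Since $\cG_F=0$, the sheaf $\cN_W$ is zero, hence flat, at all points above the image of $\gamma$. Lemma~\ref{lem:flatten}\ref{itm:basechange} now gives $\theta(\gamma(0))=t(\cG)$ and $\theta(\gamma(\infty))=0$. These values agree by Proposition~\ref{prop:curves}.
\end{proof}

\begin{prop}\label{prop:pairing}
For all projective $S$--schemes $Z$ and all fields $F$, there are biadditive pairings
\[ \langle-,-\rangle\colon G_0(Z_F)\times H^i(Z,\cO_Z)\to\cH^i(F) \]
such that $\langle[\cG_F],\xi\rangle=t(\cG)$ for every model $B$ of $F$ and every coherent sheaf $\cG$ on $Z_B$. They have the following properties.
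\begin{enumerate}
\item\label{itm:point} For $z\in Z(F)$, we have $\langle[\cO_z],\xi\rangle=\xi(z)$.
\item\label{itm:extension} They commute with extensions of $F$.
\item\label{itm:projection} For a morphism $\varphi\colon Z'\to Z$ of projective $S$--schemes and $\alpha\in G_0(Z'_F)$, we have $\langle\varphi_*\alpha,\xi\rangle=\langle\alpha,\varphi^*\xi\rangle$.
\end{enumerate}
\end{prop}
\begin{proof}
We first show that $t(\cG)$ depends only on $\cG_F$. Let $B'$ be a high model, and let $\cG'$ be the quotient of $\cG_{B'}$ by its torsion. As $\cG'$ is flat and $\cG_{B'}$ is admissible, the torsion is admissible. Additivity and Lemma~\ref{lem:torsion} give $t(\cG)=t(\cG')$.

If a map $\cG_1\to\cG_2$ is an isomorphism over $F$, then $\cG_1'\to\cG_2'$ is an injection of flat sheaves. Its cokernel is admissible and vanishes over $F$, so $t(\cG_1)=t(\cG_2)$ for the same reason. Finally, any two extensions of $\cG_F$ can be pulled back to a common model $B$. There, both map to a third extension, namely the sum of their images in the pushforward of $\cG_F$ to $Z_B$.

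A surjection of coherent sheaves on $Z_F$ extends to a surjection of flat sheaves over a high model, and the kernel of the latter is flat. Hence $t$ is additive and defines the pairing.

For \ref{itm:point}, we extend $\cO_z$ by the structure sheaf of the graph of a morphism $B\to Z$, and use \ref{T2}. Property \ref{itm:extension} follows from Lemma~\ref{lem:flatten}\ref{itm:basechange}.

For \ref{itm:projection}, let $\cG$ be a coherent sheaf on $Z'_B$ which is flat over $B$, and let $\cO(1)$ be very ample on $Z'$. For $m\gg0$, the sheaf $\cG(m)$ has no higher direct images under $\varphi_B$. Then $\varphi_{B*}\cG(m)$ locally has a finite right resolution by flat $\cO_B$--modules, so it is flat over $B$. Both sheaves have the same derived pushforward to $B$, with the same action of $\xi$. This proves the formula for $\alpha=[\cG_F(m)]$ with $m\gg0$. Since $1-[\cO(1)]$ acts nilpotently on $G_0(Z'_F)$, the class $[\cG_F]$ is an integral combination of these.
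\end{proof}

If $Y$ is a projective $F$--scheme and $h\colon Y\to Z$ is a morphism over $S$, we write $h_*$ for the pushforward along the induced morphism $Y\to Z_F$.

\begin{lem}\label{lem:generic}
Let $Y$ be a regular projective variety over $F$, and let $h\colon Y\to Z$ be a morphism. If the value of $\xi$ at the point $\Spec F(Y)\to Z$ is zero, then $\langle h_*[\cO_Y],\xi\rangle=0$.
\end{lem}
\begin{proof}
By assumption, this point extends to a morphism $\varphi\colon Z'\to Z$ from a model of $F(Y)$ such that $\varphi^*\xi=0$. Let $Y'$ be the closure of the image of $\Spec F(Y)$ in $Y\times_SZ'$, with projections $\nu\colon Y'\to Y$ and $h'\colon Y'\to Z'$. Then $\nu$ is birational and $h\nu=\varphi h'$. By Lemma~\ref{lem:modification}\ref{itm:lift}, we can write $[\cO_Y]=\nu_*\alpha$. Hence
\[ \langle h_*[\cO_Y],\xi\rangle=\langle\varphi_*h'_*\alpha,\xi\rangle=\langle h'_*\alpha,\varphi^*\xi\rangle=0. \qedhere \]
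\end{proof}

In the next statement, an Euler characteristic takes the place of the degree of a zero--cycle, in the spirit of \cite{ELW15}.

\begin{prop}\label{prop:chi}
Let $Y$ be a regular projective variety over $F$. The kernel of $\cH^i(F)\to\cH^i(F(Y))$ is killed by $\chi(Y,\cO_Y)$.
\end{prop}
\begin{proof}
Represent an element of the kernel by $\xi\in H^i(B,\cO_B)$, where $B$ is a model of $F$ with generic point $b\in B(F)$. Let $h$ be the composite $Y\to\Spec F\to B$. Then $h_*[\cO_Y]=\chi(Y,\cO_Y)[\cO_b]$, so $\chi(Y,\cO_Y)\,\xi(b)=0$ by Lemma~\ref{lem:generic}.
\end{proof}

\subsection{Vanishing results}

We begin with the base. If resolutions of singularities exist, the following is a consequence of \cite{CR15}. We give an argument that does not need them.

\begin{prop}\label{prop:base}
If $S$ is regular, then $\cH^i(K)=0$ for all $i>0$.
\end{prop}
\begin{proof}
Let $Z\subseteq\bP^n_S$ be a model of $K$ with generic point $z\in Z(K)$, and let $\xi\in H^i(Z,\cO_Z)$. We have to show that $\xi(z)=0$. For a second model $B$ of $K$, consider the coherent sheaves
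\[ \cT_j\coloneqq\Tor_j^{A}(\cO_Z,\cO_B) \]
on $Z_B$. We have $(\cT_0)_K=\cO_z$, and $(\cT_j)_K=0$ for $j>0$.

We claim that all $\cT_j$ are admissible if $B$ is high. Since $\bP^n_S$ is regular, $\cO_Z$ has a finite locally free resolution $\cE_\bullet$, and $\cT_j$ is the $j$--th homology sheaf of $\cE_{\bullet,B}$. In particular, $\cT_j=0$ for $j\gg0$. Cokernels commute with pullback, so by Lemma~\ref{lem:flatten}\ref{itm:flatten} we may assume that all differentials of $\cE_{\bullet,B}$ have admissible cokernel. Their images are then flat over $B$, and hence so are their kernels. This proves the claim.

Let $C^\bullet$ be the \v{C}ech complex of $\cO_Z$, and let $u\colon C^\bullet\to C^{\bullet+i}$ be the cup product with a cocycle representing $\xi$. Since $A$ is regular, $C^\bullet$ is a perfect complex of $A$--modules. The trace of $u$ lies in $H^i(S,\cO_S)=0$. By \ref{T1}, the trace of $u$ on $C^\bullet\otimes^L_A\cO_B$ is zero as well.

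Choose a projective Cartan--Eilenberg resolution $P^{\bullet,\bullet}\to C^\bullet$, and lift $u$ to a map of double complexes $P^{\bullet,\bullet}\to P^{\bullet+i,\bullet}$ \cite[XVII.1]{CE56}. The total complex of $P^{\bullet,\bullet}\otimes_A\cO_B$ represents $C^\bullet\otimes^L_A\cO_B$. We filter it by the canonical truncations in the second index, which the lift of $u$ respects. Sufficiently low truncations are acyclic. Up to shift and quasi--isomorphism, the graded pieces are the complexes
\[ \Tor_j^A(C^\bullet,\cO_B)=C(\cT_j), \]
which are perfect by the claim. The map induced on them is $\Tor_j^A(u,\cO_B)$, that is, the cup product with our cocycle. Therefore \ref{T3} gives
\[ \sum_j\pm\tr(\xi\mid\cT_j)=0. \]
By Proposition~\ref{prop:pairing}, the image of the left--hand side in $\cH^i(K)$ is $\pm\xi(z)$.
\end{proof}

We now pass from a field to the function field of a variety over it.

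\begin{thm}\label{thm:fields}
Let $V$ be a smooth projective geometrically integral variety over $F$, and set $E\coloneqq F(V)$.
\begin{enumerate}
\item\label{itm:fields torsion} If $V$ has torsion order $N<\infty$, then $N$ kills the cokernel of $\cH^i(F)\to\cH^i(E)$.
\item\label{itm:fields surface} If $V$ is geometrically rational and $\dim V\leq2$, then $\cH^i(F)\to\cH^i(E)$ is an isomorphism.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\eta\in\cH^i(E)$ be represented by $\xi\in H^i(Z,\cO_Z)$, where $Z$ is a model of $E$ with generic point $z\in Z(E)$. Choose a projective birational morphism $\nu\colon V'\to V$ such that $z$ extends to a morphism $h\colon V'\to Z$. Let $\delta\in V(E)$ and $\delta'\in V'(E)$ be the generic points, so that $\nu^!\delta=\delta'$ and $h(\delta')=z$.

For \ref{itm:fields torsion}, write $N\delta=c_E$ with $c\in\CH_0(V)$. Then $N\delta'=(\nu^!c)_E$ by Lemma~\ref{lem:modification}\ref{itm:gysin}. By Proposition~\ref{prop:pairing}, it follows that
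\[ N\eta=\langle h_*(N\delta'),\xi\rangle \]
is the image of $\langle h_*\nu^!c,\xi\rangle\in\cH^i(F)$.

In \ref{itm:fields surface}, injectivity follows from Proposition~\ref{prop:chi}, because $\chi(V,\cO_V)=1$. To prove surjectivity, we take $\nu$ to be a composition of blow--ups of closed points \cite[Tag 0AHI]{Stacks}, or the identity if $\dim V\leq 1$. Then $V'$ is regular and $\chi(V',\cO_{V'})=1$. Let $L\coloneqq F(V\times_FV)$, and let $\eta_1,\eta_2\in\cH^i(L)$ be the images of $\eta$ under the two embeddings $E\to L$.

\smallskip
\noindent\textit{Step 1: we have $\eta_1=\eta_2$.}
The two embeddings define points $\delta_1,\delta_2\in V(L)$. By Corollary~\ref{cor:splitting variety}, there is a smooth projective variety $Y$ over $L$ such that $\chi(Y,\cO_Y)=1$ and $\delta_1=\delta_2$ in $\CH_0(V_{L(Y)})$. Both points lie in the locus over which $\nu$ is an isomorphism. Applying $h_*\nu^!$ and pairing with $\xi$, we see that $\eta_1$ and $\eta_2$ have the same image in $\cH^i(L(Y))$. Hence $\eta_1=\eta_2$ by Proposition~\ref{prop:chi}.

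\smallskip
\noindent\textit{Step 2: the class $\eta$ comes from $\cH^i(F)$.}
The scheme $V'_E$ is a projective variety over $E$ with function field $L$. It is regular, because $V'$ is regular and $E/F$ is separable. Consider the morphism
\[ q\coloneqq(h,z)\colon V'_E=V'\times_F\Spec E\to Z\times_SZ. \]
The value of $p_1^*\xi-p_2^*\xi$ at the generic point of $V'_E$ is $\eta_1-\eta_2=0$. By Lemma~\ref{lem:generic} and Proposition~\ref{prop:pairing}\ref{itm:projection}, we get
\[ \langle(p_1q)_*[\cO_{V'_E}],\xi\rangle=\langle(p_2q)_*[\cO_{V'_E}],\xi\rangle\quad\text{in }\cH^i(E). \]
The left--hand side is the image of $\langle h_*[\cO_{V'}],\xi\rangle\in\cH^i(F)$. The morphism $p_2q$ factors through the $E$--point $z$, so the right--hand side is $\chi(V',\cO_{V'})\,\xi(z)=\eta$.
\end{proof}

From now on, the base $S$ is no longer assumed to be affine.

\begin{thm}\label{thm:towers}
Let $f\colon X\to S$ be a proper surjective morphism of varieties. Assume that $S$ is regular with function field $K$, and that $X$ is regular or Cohen--Macaulay of klt type. Suppose that there is a tower
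\[ K=F_0\subseteq F_1\subseteq\dots\subseteq F_m=K(X),\qquad F_j=F_{j-1}(V_j), \]
where each $V_j$ is a smooth projective geometrically integral variety over $F_{j-1}$. Suppose also that each $V_j$ is either geometrically rational of dimension at most two, in which case we set $N_j=1$, or has finite torsion order $N_j$. Then $f_*\cO_X=\cO_S$, and $N_1\cdots N_m$ kills $R^if_*\cO_X$ for all $i>0$.
\end{thm}
\begin{proof}
The field $K$ is algebraically closed in $K(X)$ and $S$ is normal, so $f_*\cO_X=\cO_S$. For the second assertion, we may assume that $S$ is affine. For $i>0$, we have $\cH^i(F_0)=0$ by Proposition~\ref{prop:base}. Theorem~\ref{thm:fields} then shows inductively that $N_1\cdots N_j$ kills $\cH^i(F_j)$. Finally, $H^i(X,\cO_X)$ injects into $\cH^i(F_m)$ by Lemma~\ref{lem:inject}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{intro:surfaces} and~\ref{intro:torsion}]
These are the two cases of Theorem~\ref{thm:towers} with $m=1$.
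\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:dvr}]
Theorem~\ref{intro:surfaces} gives $R\Gamma(X,\cO_X)=R$. Since $X$ is flat over $R$, base change gives $R\Gamma(X_k,\cO_{X_k})=k$. In particular, $H^1(X_k,\cO_{X_k})$ and $H^2(X_k,\cO_{X_k})$ vanish, so every line bundle on $X_k$ extends uniquely to all infinitesimal neighborhoods of $X_k$. If $R$ is complete, Grothendieck's existence theorem yields $\Pic(X)\cong\Pic(X_k)$.
\end{proof}

\begin{ex}\label{ex:enriques}
Let $k$ be an algebraically closed field of characteristic two. Take an Enriques surface over $k$ which has an \'etale double cover by a K3 surface. By \cite{Lie15}, it lifts to a smooth projective scheme $X$ over a complete discrete valuation ring $R$ of mixed characteristic. The cover lifts to an \'etale double cover $X'\to X$ with $H^0(X',\cO_{X'})=R$ and $H^1(X',\cO_{X'})=0$. The Hochschild--Serre spectral sequence then gives an injection
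\[ R/2R=H^2(\Z/2\Z,R)\hookrightarrow H^2(X,\cO_X). \]
The geometric generic fiber has torsion order two \cite{Kah17}, and so does the generic fiber after a finite extension of $R$. The annihilator of $H^2(X,\cO_X)$ is then exactly $2R$, so Theorem~\ref{intro:torsion} is optimal in this case.
\end{ex}

\begin{thebibliography}{CTHS05}

\bibitem[Ama26]{Ama26}
G.~Amazeen, \emph{Higher direct images of the structure sheaf over a Dedekind domain}, arXiv:2602.13881.

\bibitem[BER12]{BER12}
P.~Berthelot, H.~Esnault and K.~R\"ulling, \emph{Rational points over finite fields for regular models of algebraic varieties of Hodge type $\geq1$}, Ann. of Math. (2) \textbf{176} (2012), 413--508.

\bibitem[BK23]{BK23}
F.~Bernasconi and J.~Koll\'ar, \emph{Vanishing theorems for threefolds in characteristic $p>5$}, Int. Math. Res. Not. IMRN (2023), 2846--2866.

\bibitem[Blo81]{Blo81}
S.~Bloch, \emph{On the Chow groups of certain rational surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{14} (1981), 41--59.

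\bibitem[BS83]{BS83}
S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem[CE56]{CE56}
H.~Cartan and S.~Eilenberg, \emph{Homological algebra}, Princeton University Press, 1956.

\bibitem[CL17]{CL17}
A.~Chatzistamatiou and M.~Levine, \emph{Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017), 1779--1835.

\bibitem[Coo88]{Coo88}
K.~R.~Coombes, \emph{Every rational surface is separably split}, Comment. Math. Helv. \textbf{63} (1988), 305--311.

\bibitem[CR11]{CR11}
A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

\bibitem[CR12]{CR12}
A.~Chatzistamatiou and K.~R\"ulling, \emph{Hodge--Witt cohomology and Witt--rational singularities}, Doc. Math. \textbf{17} (2012), 663--781.

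\bibitem[CR15]{CR15}
A.~Chatzistamatiou and K.~R\"ulling, \emph{Vanishing of the higher direct images of the structure sheaf}, Compos. Math. \textbf{151} (2015), 2131--2144.

\bibitem[CT83]{CT83}
J.-L.~Colliot-Th\'el\`ene, \emph{Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. Math. \textbf{71} (1983), 1--20.

\bibitem[CTHS05]{CTHS05}
J.-L.~Colliot-Th\'el\`ene, D.~Harari and A.~N.~Skorobogatov, \emph{Compactification \'equivariante d'un tore (d'apr\`es Brylinski et K\"unnemann)}, Expo. Math. \textbf{23} (2005), 161--170.

\bibitem[CTP16]{CTP16}
J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 371--397.

\bibitem[ELW15]{ELW15}
H.~Esnault, M.~Levine and O.~Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. \textbf{24} (2015), 693--718.

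\bibitem[Ful98]{Ful98}
W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Ill71]{Ill71}
L.~Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. \textbf{239}, Springer, 1971.

\bibitem[Kah17]{Kah17}
B.~Kahn, \emph{Torsion order of smooth projective surfaces}, with an appendix by J.-L.~Colliot-Th\'el\`ene, Comment. Math. Helv. \textbf{92} (2017), 839--857.

\bibitem[Kol86]{Kol86}
J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. (2) \textbf{123} (1986), 11--42.

\bibitem[Lie15]{Lie15}
C.~Liedtke, \emph{Arithmetic moduli and lifting of Enriques surfaces}, J. Reine Angew. Math. \textbf{706} (2015), 35--65.

\bibitem[MRS26]{MRS26}
A.~Merici, K.~R\"ulling and S.~Saito, \emph{Birational and $\mathbf{A}^1$-invariant lattices in the cohomology of the structure sheaf over non-archimedean fields}, arXiv:2605.22046.

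\bibitem[Sta]{Stacks}
The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\end{thebibliography}

\end{document}
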